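\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{clm}{Claim}
\newcommand*{\eqdef}{\stackrel{\text{\tiny{def}}}{=}}
\DeclareMathOperator{\LCS}{LCS}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\0}{\textsf{0}}
\newcommand*{\1}{\textsf{1}}
\newcommand*{\2}{\textsf{2}}

\begin{document}

\title{A uniform bound for longest common subsequences in sets of words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that among any $r+k+2$ words of length $n$ over a $k$-letter alphabet, some two have a common subsequence of length at least $\frac nk+c(\frac nk)^{1-1/r}$, where $c>0$ is an absolute constant. For each $k$, the second term has the right order of magnitude simultaneously for all $r$ and $n$. This answers a question of Bukh and Ma. In particular, for every small fixed $\epsilon>0$, the number of binary words needed to force a common subsequence of length $(\frac12+\epsilon)n$ is $\Theta(\log n)$. The previous upper bound, due to Guruswami, He and Li, was quasipolynomial in $n$.
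\end{abstract}

\section{Introduction}
We write $[k]^n$ for the set of \emph{words} of length $n$ over the alphabet $[k]\eqdef\{1,\dotsc,k\}$. Erasing some letters of a word leaves a \emph{subsequence}, which is a \emph{subword} if the surviving letters were consecutive. Let $\LCS(u,v)$ be the greatest length of a word that is a subsequence of both $u$ and $v$. Following Bukh and Ma \cite{BM}, let $\LCS(t,[k]^n)$ be the largest $K$ such that every list of $t$ words from $[k]^n$ has two entries $u,v$ with $\LCS(u,v)\ge K$.

Put $N\eqdef n/k$. Among more than $k$ words, two share their most frequent letter, and so have a common subsequence of length at least $N$. Bukh and Ma determined the surplus over $N$ for a fixed number of words: if $n\ge k(10r)^{9r}$, then
\[
 \Omega(r^{-9}k^{-1})\,N^{1-1/r}\le \LCS(r+k+2,[k]^n)-N\le O(k)\,N^{1-1/r}.
\]
They asked whether the dependence of the coefficient on $r$ can be removed, and in particular whether $\Theta(\log n)$ words force a surplus of $0.01N$.

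The question matters in coding theory, since a set of binary words corrects $pn$ adversarial deletions precisely when all its pairs satisfy $\LCS(u,v)<(1-p)n$. Bukh, Guruswami and H\aa stad \cite{BGH} found exponentially large such sets for every $p<\sqrt2-1$. The first linear surplus was obtained by Guruswami, He and Li \cite{GHL}. They proved that there are constants $A,\delta>0$ such that, for large $n$, any $2^{(\log n)^A}$ binary words include two with $\LCS(u,v)\ge(\frac12+\delta)n$. Their method sorts words into $O(\log n)$ types, as does its algorithmic version by He and Li \cite{HL}. However, words of the same type are only shown to have \emph{subwords} that match well, and the quasipolynomial bound comes from making the types agree on polylogarithmically many blocks.

Our main result removes the factor $r^{-9}k^{-1}$ from the lower bound, together with the requirement that $n$ be large in terms of $r$.

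\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that for all integers $n\ge k\ge2$ and $r\ge1$,
\[
 \LCS(r+k+2,[k]^n)\ge \frac nk+c\Bigl(\frac nk\Bigr)^{1-1/r}.
\]
\end{thm}

For each $k$ this is sharp, uniformly in $r$ and $n$, by the construction in \cite{BM}. We recall that construction with one change, which improves its dependence on $k$: every second word is reversed. Take an integer $1\le\lambda\le N^{1/r}$, and let $N'$ be the least multiple of $\lambda^{r-1}$ with $N'\ge N$. Put $m_i\eqdef\lambda^i$ for $0\le i<r$, and $m_r=m_{r+1}\eqdef N'$. Let $w_i$ be the word
\[
 (\1^{m_i}\2^{m_i}\dotsb\textsf{k}^{m_i})^{N'/m_i}
\]
if $i$ is even, and its reverse if $i$ is odd. Here exponents denote repetition. Clearly $\LCS(w_r,w_{r+1})=N'$. Suppose that $i<j$ and $i<r$, and that a common subsequence of $w_i$ and $w_j$ uses $U$ runs of $w_i$, with letters $a_1,\dotsc,a_U$. Let $d_l\in\{0,\dotsc,k-1\}$ be the number of steps from $a_l$ to $a_{l+1}$ in the cyclic order of $w_j$. Then $\sum d_l\le kN'/m_j$. The indices of the $l$'th and $(l+1)$'st used runs of $w_i$ differ by at least $k-\mu d_l$, where $\mu=1$ if $j-i$ is odd and $\mu=k$ otherwise. Hence $k(U-1)-\mu\sum d_l\le kN'/m_i$, and the subsequence has length at most $Um_i\le N'+2\mu N'm_i/m_j$. Truncating $w_0,\dotsc,w_{r+1}$ to length $n$ and adding the $k$ constant words, we obtain a surplus of $O(N/\lambda+kN/\lambda^2+k\lambda^{r-1})$. The choices $\lambda=\lfloor N^{1/r}\rfloor$ and $\lambda=\lfloor (N/k)^{1/r}\rfloor$ give, for an absolute constant $C\geq1$,
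\begin{equation}\label{eq:upper}
 \LCS(r+k+2,[k]^n)-N\le
 \begin{cases}
  Ck\,N^{1-1/r}&\text{always},\\
  Ck^{1/r}N^{1-1/r}&\text{if }N\ge k^{r+1}.
 \end{cases}
\end{equation}
So Theorem~\ref{thm:main} is sharp up to an absolute constant when $r\ge\log_2k$ and $N\ge k^{r+1}$. Solving Theorem~\ref{thm:main} and \eqref{eq:upper} for $r$ yields the following.

\begin{thm}\label{thm:log}
Let $n\ge k\ge 2$ and $0<\epsilon<c$. The least $r\ge1$ for which $\LCS(r+k+2,[k]^n)\ge(1+\epsilon)\frac nk$ satisfies
\[
 \frac{\log(n/k)}{\log(Ck/\epsilon)}\le r\le 1+\frac{\log (n/k)}{\log(c/\epsilon)}.
\]
\end{thm}

Thus, for every sufficiently small fixed $\delta>0$, the largest binary code of length $n$ correcting $(\frac12-\delta)n$ deletions has $\Theta(\log n)$ words. Our proof uses compactness and gives no numerical value of $c$. We therefore obtain the order $\Theta(\log n)$ for all small $\epsilon$, but we do not show that the particular value $\epsilon=0.01$ mentioned in \cite{BM} is small enough.

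Section~\ref{sec:red} reduces Theorem~\ref{thm:main} to a statement about just two binary words, Theorem~\ref{thm:trim}. That statement is proved in Section~\ref{sec:proof}, and Section~\ref{sec:problems} describes what remains open.

\section{Reductions}\label{sec:red}
A binary word is \emph{balanced} if half of its letters are $\0$'s. To avoid losing a factor of $k$ in the passage to two letters, we give each word its own tolerance.

\begin{thm}\label{thm:binary}
There is an absolute constant $c'>0$ with the following property. Let $r,n\ge1$, let $w_1,\dotsc,w_{r+2}\in\{\0,\1\}^n$ be balanced, and let $s_1,\dotsc,s_{r+2}\ge0$ satisfy $\LCS(w_i,w_j)\le n/2+s_i+s_j$ for all $i\ne j$. Then the mean of the $s_i$ is at least $c'n^{1-1/r}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:binary}]
Take $r+k+2$ words, and let $K=N+s$ be the largest $\LCS$ of a pair of them. Each letter occurs more than $K$ times in at most one word. So we can select $r+2$ words in which no letter does. In each of these, the amounts by which the $k$ letter counts fall short of $K$ add up to $ks$. Hence some two letters have a total shortfall of at most $2(r+2)s$ over the selected words.

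Erase all other letters, and append $s_i$ letters to the $i$'th word so that both letters occur exactly $K$ times. The new words are balanced of length $2K$, the $i$'th and $j$'th have $\LCS$ at most $K+s_i+s_j$, and the mean of the $s_i$ is at most $2s$. Therefore $2s\ge c'(2K)^{1-1/r}\ge c'N^{1-1/r}$.
\end{proof}

From now on all words are binary, and their runs may have arbitrary real lengths. In other words, a word $w$ is a step function from a bounded interval, by default $[0,|w|]$, to $\{\0,\1\}$. Its restriction to an interval $I=[x,y]$ is the subword $w[I]=w[x,y]$. Subwords that share only an endpoint count as disjoint. A subsequence is obtained by cutting out finitely many intervals, and $\LCS$ is the supremum of the lengths of common subsequences. This allows us to rescale words, and it does not change the $\LCS$ of ordinary words. Indeed, a common subsequence of real length $x$ contains $\lceil x\rceil$ points at unit spacing, and for a generic choice they come from distinct letters in each of the two words.

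Let $|w|_0$ and $|w|_1$ be the total lengths of the $\0$'s and of the $\1$'s in $w$. Put
\[
 S(w)\eqdef|w|_1-|w|_0,\qquad \Lambda(u,v)\eqdef2\LCS(u,v).
\]
We have $\Lambda(uu',vv')\ge\Lambda(u,v)+\Lambda(u',v')$. Matching only the more frequent letter of $u$ shows that
\begin{equation}\label{eq:trivial}
 \Lambda(u,v)\ge\min\bigl(|u|,\ |v|-|S(v)|\bigr).
\end{equation}
Let $V_m(w)$ be the maximum of $\sum_J|S(J)|$ over all families of at most $m$ disjoint subwords $J$ of $w$. We call $\omega(w)\eqdef V_1(w)$ the \emph{discrepancy} of $w$. As $m$ grows, $V_m(w)$ does not decrease and $V_m(w)/m$ does not increase. Furthermore, $V_m(ww')\le V_m(w)+V_m(w')$, and $V_m(w)=|w|$ if $w$ has at most $m$ runs.

\begin{clm}\label{clm:runs}
For all $m\ge1$ we have $\Lambda(u,v)\ge\min\bigl(|u|+V_m(u),\ |v|-3V_m(v)\bigr)$.
\end{clm}
\begin{proof}
A family attaining $V_m(u)$ cuts $u$ into at most $2m+1\le 3m$ pieces. Keep the more frequent letter in each piece. This gives a subsequence $z$ with at most $3m$ runs and $2|z|\ge|u|+V_m(u)$. Embed $z$ into $v$ greedily from the left. If $z$ does not fit, then $v$ is cut into at most $3m$ pieces, in each of which all occurrences of one letter are used. Twice the length of the embedded part is then at least $|v|-V_{3m}(v)\ge|v|-3V_m(v)$.
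\end{proof}

By \eqref{eq:trivial}, two balanced words of length $n$ have $\Lambda\ge n$. The heart of the paper is that, if the discrepancies are small, one of the two words has a constant fraction of its length to spare.

\begin{thm}\label{thm:trim}
There is an absolute constant $0<\theta<1/2$ with the following property. Let $u,v$ be words of length $n$ with $\omega(u),\omega(v)\le\theta n$, and write $w^\circ\eqdef w[\theta n,(1-\theta)n]$. Then $\Lambda(u,v^\circ)\ge n$ or $\Lambda(u^\circ,v)\ge n$.
\end{thm}

We say that $v$ \emph{can be trimmed} in the first case, and that $u$ can be trimmed in the second. For the rest of this section we assume Theorem~\ref{thm:trim}.

Put $\kappa\eqdef\theta/120$. A balanced word $w\in\{\0,\1\}^n$ is \emph{flat} on an interval $I\subset[0,n]$ if $|S(w[0,x])|\le\kappa|I|$ for all $x\in I$. Let $I'$ be the middle third of $I$, and let $m_I(w)$ be the least $m$ with $V_m(w[I'])\ge2\kappa|I|$. Since $w$ has at most $n$ runs, $1\le m_I(w)\le n$.

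\begin{clm}\label{clm:ratio}
If balanced words $u,v\in\{\0,\1\}^n$ are flat on $I$, then
\[
 \Lambda(u,v)\ge n+\kappa|I|\min\Bigl(\frac{m_I(u)}{m_I(v)},\frac{m_I(v)}{m_I(u)}\Bigr).
\]
\end{clm}
\begin{proof}
Let $x_0<x_1<x_2<x_3$ be the endpoints of the thirds of $I$. Put $g\eqdef2\kappa|I|$ and $h\eqdef\theta|I|/3=20g$. Every subword of $u$ or $v$ with endpoints in $I\cup\{0,n\}$ has $|S|\le g$. In particular, Theorem~\ref{thm:trim} applies on $[x_0,x_1]$ and on $[x_2,x_3]$.

Suppose first that different words can be trimmed, say $v$ on $[x_0,x_1]$ and $u$ on $[x_2,x_3]$. Cut the words at the points
\[
\begin{array}{lllll}
 u:&x_0,&x_1,&x_2+h,&x_3-h,\\
 v:&x_0+h,&x_1-h,&x_2,&x_3,
\end{array}
\]
and match corresponding pieces. Using \eqref{eq:trivial} for the first, third and fifth pairs, we get $\Lambda(u,v)\ge n+h-g$, which suffices.

Otherwise the same word, say $v$, can be trimmed on both intervals. Let $m\eqdef m_I(v)$. By minimality of $m$ we have $V_m(v[I'])\le2g$, whereas $V_m(u[I'])\ge g\min(1,m/m_I(u))$. Let $y$ be the midpoint of $I$. Reversing both words if necessary, assume that $V_m(u[x_1,y])\ge\frac12V_m(u[I'])$. This time cut at
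\[
\begin{array}{llllll}
 u:&x_0,&x_1,&y,&x_2,&x_3,\\
 v:&x_0+h,&x_1,&y+h/2,&x_2+h,&x_3-h.
\end{array}
\]
For each pair other than the third, $\Lambda$ is at least the length of the piece of $u$, by trimming or by \eqref{eq:trivial}. The third pair lies within $I'$. By Claim~\ref{clm:runs}, its $\Lambda$ exceeds the length of the piece of $u$ by at least
\[
 \min\bigl(V_m(u[x_1,y]),\ h/2-6g\bigr)\ge\tfrac g2\min\bigl(1,m/m_I(u)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}, assuming Theorem~\ref{thm:trim}]
Put $\sigma\eqdef\kappa^3/12$ and $\epsilon_i\eqdef s_i/(\sigma n)$. We shall find $r$ \emph{factors} whose product is at least $1/n$, such that each factor is a sum of some $\epsilon_i$'s and no index is used more than twice in total. The inequality of arithmetic and geometric means then gives $n^{-1/r}\le\frac2r\sum\epsilon_i$, which proves the theorem with $c'=\sigma/6$.

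Call $w_i$ \emph{good} if $\epsilon_i\le1$, and let $q+2$ be the number of good words. Each of the other $r-q$ words supplies a factor $\epsilon_i>1$. So we may assume $q\ge1$, and we need $q$ factors from the good words with product at least $1/n$.

The functions $S_i(x)\eqdef S(w_i[0,x])$ are $1$-Lipschitz. As in \cite{BM}, matching one letter before $x$ and the other letter after $x$ shows that, for $i\neq j$,
\begin{equation}\label{eq:sign}
 \min\bigl(|S_i(x)|,|S_j(x)|\bigr)\le s_i+s_j\qquad\text{whenever }S_i(x)S_j(x)\ge0.
\end{equation}
Also, if $w_1,\dotsc,w_t$ are flat on an interval $I$ of length at least $\kappa^2n/4$, and are numbered so that the values $m_i\eqdef m_I(w_i)$ do not increase, then Claim~\ref{clm:ratio} gives
\begin{equation}\label{eq:chain}
 \frac{m_{i+1}}{m_i}\le\frac{2(s_i+s_{i+1})}{\kappa|I|}\le\epsilon_i+\epsilon_{i+1}\qquad(1\le i<t).
\end{equation}

Suppose that at every $x$ at most one good word has $|S_i(x)|>\kappa^2n/2$. If some good word has $|S_i(x)|>\kappa n$ at some $x$, take an interval $I\ni x$ of length $\kappa n/2$. That word has $|S_i|>\kappa n/2$ throughout $I$, so the other $q+1$ good words are flat on $I$. If there is no such word, all good words are flat on $I=[0,n]$. Either way, \eqref{eq:chain} with $t=q+1$ supplies $q$ factors with product at least $m_{q+1}/m_1\ge1/n$.

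In the remaining case, two good words $w_a,w_b$ have $|S_a|,|S_b|>\kappa^2n/4$ throughout an interval $I$ of length $\kappa^2n/4$. By \eqref{eq:sign}, $S_a$ and $S_b$ have opposite signs on $I$. By \eqref{eq:sign} again, each of the other $q$ good words satisfies $|S_i|\le s_i+s_a+s_b\le3\sigma n=\kappa|I|$ on $I$. So \eqref{eq:chain} with $t=q$ supplies $q-1$ factors with product at least $m_q/n$. The last factor comes from
\[
 \frac1{m_q}\le\frac{\omega(w_q[I])}{2\kappa|I|}\le\frac{s_q+s_a+s_b}{\kappa|I|}\le\epsilon_q+\epsilon_a+\epsilon_b.\qedhere
\]
\end{proof}

\section{The proof of Theorem~\ref{thm:trim}}\label{sec:proof}
Here is the plan. We introduce a quantity $\Phi_L$ that measures how much a word oscillates on scales above $L$. If $\Phi_L$ is noticeably larger for one word than for the other on some long interval, then the first word has length to spare there. To find such an interval, we study the limiting shape of the table of $\LCS$'s of prefixes near its diagonal. We show that this shape has at most one crease, and then we exclude the crease by zooming in on it.

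Three devices come from \cite{BM}: measuring position by the number of preceding $\1$'s, switching to $\0$'s on subwords rich in $\0$'s, and shifting one word at random. The two alternatives in the proof of Claim~\ref{clm:tight} are versions of the Green and Blue--Yellow strategies of \cite{GHL}.

For $L\ge0$ define
\[
 \Phi_L(w)\eqdef\max\sum_J\bigl(|J|_0-2|J|_1-L\bigr),
\]
where the maximum is over finite, possibly empty, families of disjoint subwords $J$ of $w$. A family attaining it cuts $w$ into \emph{members} and \emph{gaps}, and every member contributes a nonnegative term. It is enough to consider subwords that begin and end with complete runs of $\0$'s. Hence $\Phi_L(w)$ is a continuous nonincreasing function of $L$. It equals $|w|_0$ at $L=0$ and vanishes for $L\ge\omega(w)$. Attaching a word of length $x$ to either end of $w$ raises $\Phi_L$ by an amount in $[0,x]$. Finally, $\Phi_L(ww')\le\Phi_L(w)+\Phi_L(w')+L$.

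\begin{clm}\label{clm:slots}
Fix $L\geq0$ and put $T(w)\eqdef|w|_1+\frac12\Phi_L(w)$. If $T(v)\ge T(u)+W$ with $W>0$, then
\[
 \Lambda(u,v)\ge|u|-\bigl(1+2|u|/W\bigr)\,\omega(u).
\]
\end{clm}
\begin{proof}
We read the point $x$ of $u$ at \emph{time} $t(x)\eqdef T(u[0,x])$. This function is continuous and nondecreasing, and it ends at $T(u)\le|u|$. Let $J=u[x,x']$ and $h=t(x')-t(x)$. Extending $u[0,x]$ by $J$ raises $\Phi_L$ by at least $\max(0,|J|_0-2|J|_1-L)$, and so
\begin{equation}\label{eq:rate}
 |J|_1\le h\qquad\text{and}\qquad|J|_0\le2h+L.
\end{equation}

Take a family attaining $\Phi_L(v)$. Each member $J$ gives a \emph{$\0$-slot} of duration $(|J|_0-L)/2$, and each gap $J$ gives a \emph{$\1$-slot} of duration $|J|_1$. The durations add up to $T(v)$. Lay the slots along the time axis as consecutive half-open intervals, in their order in $v$, starting from $-\xi$, where $\xi\in[0,W)$ is uniformly random. They cover $[0,T(u)]$. Keep those $\0$'s of $u$ that are read during $\0$-slots and those $\1$'s that are read during $\1$-slots. By \eqref{eq:rate}, what is kept during a slot fits into the corresponding piece of $v$. So we have a common subsequence.

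The probability $p(t)$ that the time $t\in[0,T(u)]$ falls into a $\0$-slot is a $(1/W)$-Lipschitz function of $t$. Put $f(x)\eqdef1-2p(t(x))$ and $S(x)\eqdef S(u[0,x])$. Twice the expected length of our subsequence is $|u|+\int f\,dS$. We have $|f|\le1$ and $|S|\le\omega(u)$, and the total variation of $f$ is at most $2|u|/W$. Integration by parts finishes the proof.
\end{proof}

Let $0\le\beta\le1$ and $\tau>0$. A pair $(u,v)$ of words of the same length $\rho$ is \emph{$(\beta,\tau)$-tight} if $\omega(u),\omega(v)\le\tau\rho$ and
\[
 \Lambda(u',v')\le(1-\beta)|u'|+\beta|v'|+\tau\rho
\]
for all subwords $u'$ of $u$ and $v'$ of $v$. Equivalently, $(v,u)$ is $(1-\beta,\tau)$-tight.

\begin{clm}\label{clm:tight}
Let $(u,v)$ be a $(\beta,\tau)$-tight pair of length $\rho$, where $\beta>0$. If $\Phi_L(u)\le\beta^2\rho/64$, then $\Phi_L(v)\le135\tau\rho/\beta^2$.
\end{clm}
\begin{proof}
Rescale so that $\rho=1$. We may assume that $L\le\tau\le\beta^2/64$, as the conclusion is trivial otherwise. Put $\zeta\eqdef\beta^2/16$. One of the eight consecutive subwords of $v$ of length $1/8$, call it $v'$, satisfies $\Phi_L(v)\le8\Phi_L(v')+7\tau$. Fix a family attaining $\Phi_L(v')$.

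Let $x(t)$ be the least $x$ with $|u[0,x]|_1=t$. The \emph{window of size $h$ at $t$} is the subword $u[x(t),x(t+h)]$. Its $\1$'s have length $h$; let $X(t,h)$ be the length of its $\0$'s. Suppose that $0\leq h\le\tau$ and that $t$ is uniform in $[t_0,t_0+\frac14]$, where $t_0\geq 0$ and $t_0+\frac14+2h\le|u|_1$. Then $X\eqdef X(t,h)$ and $X'\eqdef X(t+h,h)$ satisfy
\begin{equation}\label{eq:windows}
\begin{gathered}
 \E X\ge h-\zeta h,\qquad \E(X-2h-L)^+\le\zeta h,\\
 \E\min(h,X')\ge\E\min(h,X)-\zeta h.
\end{gathered}
\end{equation}
The first inequality holds because $\E X=4\int_0^hX(t_0+y,\frac14)\,dy\ge h(1-4\tau)$. For the second, group the values of $t$ by their residue modulo $h$. The windows in one group are disjoint, so the expectation is at most $4h\Phi_L(u)$. The third holds because the laws of $t$ and $t+h$ are at total variation distance $4h\le\zeta$.

We now assign consecutive windows of $u$ to the gaps and members of $v'$, from left to right. The first window is at a uniformly random $\xi\in[0,\frac14]$, and the sizes will not depend on $\xi$. A gap $J$ receives size $|J|_1$. For a member $J$ write
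\[
 a\eqdef|J|_1,\qquad b\eqdef|J|_0,\qquad h\eqdef(b-L)/2,
\]
and note that $a\le h\le b/2\le b-a\le\tau$. This member receives size $h$ or $2h$, as decided below. Whatever the decisions, the sizes add up to at most $\frac18$. As $|u|_1\ge\frac38$, all the windows exist and \eqref{eq:windows} applies at every member.

The \emph{profit} of a piece $J$ with window $J'$ is $\LCS(J',J)-(1-\beta)|J'|_1-\beta|J|_1$. Gaps have nonnegative profit. For a member, let $X$ and $X'$ refer to the place where its window starts, and put $D\eqdef\E(h-X)^+$.

If $D\ge\beta h/4$, choose size $h$. Matching the better of the two letters gives
\[
 \LCS(J',J)\ge\max\bigl(a,\min(b,X)\bigr)=X-(X-b)^++(a-X)^+.
\]
By \eqref{eq:windows}, the expected profit is at least
\[
 \beta(h-a)+\E(a-X)^+-2\zeta h\ge\beta D-2\zeta h\ge\beta^2h/8.
\]
If $D<\beta h/4$, choose size $2h$. Since $b\ge2h$, matching $\0$'s gives $\LCS(J',J)\ge\min(h,X)+\min(h,X')$. The expected profit is at least
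\[
 2(h-D)-\zeta h-2(1-\beta)h-\beta a\ge\beta h-2D-\zeta h\ge\beta^2h/8.
\]

The numbers $2h$ add up to at least $\Phi_L(v')$, so the expected total profit is at least $\beta^2\Phi_L(v')/16$. On the other hand, if $u'$ is the union of the windows, then the total profit is at most $\LCS(u',v')-(1-\beta)|u'|_1-\beta|v'|_1$, which is at most $\tau$ by tightness. Hence $\Phi_L(v)\le128\tau/\beta^2+7\tau$.
\end{proof}

Let the \emph{scale} $\ell(w)$ be the least $L\ge 0$ with $\Phi_L(w)\le|w|/64$. Put $\tau_0\eqdef10^{-5}$.

\begin{clm}\label{clm:scale}
\textup{(a)} If $0<\beta<1$, then for sufficiently small $\tau$ no pair is $(\beta,\tau)$-tight.

\textup{(b)} If $(u,v)$ is a $(1,\tau_0)$-tight pair of length $\rho$, then $\ell(v)<\ell(u)$, and $\Phi_L(u)-\Phi_L(v)\ge\rho/100$ for $L=\ell(u)$.
\end{clm}
\begin{proof}
(a) Put $\gamma\eqdef\min(\beta,1-\beta)$. By continuity, some $L$ satisfies $\max(\Phi_L(u),\Phi_L(v))=\gamma^2\rho/64$. Claim~\ref{clm:tight}, applied to $(u,v)$ and to $(v,u)$, bounds this maximum by $135\tau\rho/\gamma^2$. This is impossible for small $\tau$.

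(b) At $L=\ell(u)$ we have $\Phi_L(u)=\rho/64$, and so $\Phi_L(v)\le\rho/500$ by Claim~\ref{clm:tight}. Since $\Phi_0(v)>\rho/64$, continuity gives $\ell(v)<L$.
\end{proof}

Next we pass to limits. A \emph{potential} for words $u,v$ is a function $F$ on the product of their domains that is $2$-Lipschitz in each variable and satisfies
\[
 F(x',y')-F(x,y)\ge\Lambda(u[x,x'],v[y,y'])\qquad\text{for }x\le x',\ y\le y'.
\]
An example is the \emph{prefix table} $F(x,y)=\Lambda(u[0,x],v[0,y])$. Call $\phi\colon\R\to\R$ a \emph{profile} if there are words $u_j,v_j$ with potentials $F_j$ such that, as $j\to\infty$, the domains of the words eventually contain every bounded interval, their discrepancies tend to $0$, and
\[
 F_j(x,y)\to x+\phi(y-x)\qquad\text{uniformly on bounded sets.}
\]
Potentials are nondecreasing in each variable. So a profile is Lipschitz, and $0\le\phi'\le1$ wherever the derivative exists.

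\begin{clm}\label{clm:limit}
Let $u_j,v_j$ be words on a common interval whose length tends to infinity, with discrepancies tending to $0$. Let $F_j$ be potentials for them such that $F_j(x,x)-x$ is bounded uniformly in $j$ and $x$. Then, along a subsequence, there are points $t_j$ whose distances to the ends of the interval tend to infinity, and a profile $\phi$, such that
\[
 F_j(t_j+x,t_j+y)-t_j\to x+\phi(y-x)\qquad\text{uniformly on bounded sets.}
\]
\end{clm}
\begin{proof}
The function $G_j(t,d)\eqdef F_j(t,t+d)-t$ is $2$-Lipschitz in $d$ and bounded at $d=0$. By \eqref{eq:trivial}, $G_j(t',d)\ge G_j(t,d)-\omega(v_j)$ whenever $t\le t'$.

Fix a positive integer $K$, and let $D$ be the set of multiples of $1/K$ in $[-K,K]$. Discard length $K$ at each end of the domain, and fill the rest with as many consecutive intervals of length $2K$ as possible. Their number tends to infinity, while $\sum_{d\in D}G_j(t,d)$ stays bounded. So across one of them this sum grows by at most $o(1)$. As no term can ever drop by more than $\omega(v_j)=o(1)$, each term is constant up to $o(1)$ on that interval. For large $j$, its midpoint $t_j$ therefore satisfies
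\[
 |G_j(t_j+x,d)-G_j(t_j,d)|\le3/K\qquad\text{for all }|x|,|d|\le K.
\]
Now let $K$ tend to infinity sufficiently slowly with $j$. By the Arzel\`a--Ascoli theorem, a subsequence of the functions $G_j(t_j,\cdot)$ converges uniformly on bounded sets. Its limit is the required $\phi$.
\end{proof}

\begin{clm}\label{clm:crease}
A profile is either affine with slope $0$ or $1$, or consists of two affine pieces, one of slope $0$ and one of slope $1$.
\end{clm}
\begin{proof}
Let $u_j,v_j,F_j$ witness that $\phi$ is a profile. Suppose that $\beta=\phi'(d)$ exists, and fix $\tau>0$. For $\rho>0$ put $I_i\eqdef[i\rho,(i+1)\rho]$ and $e\eqdef\lfloor d/\rho\rfloor$. On $I_i\times I_{i+e}$ we have $|y-x-d|\le2\rho$. So if $\rho$ is small enough, then on each such square $x+\phi(y-x)$ is within $\tau\rho/4$ of $(1-\beta)x+\beta y$ plus a constant. Consequently, for each fixed $i$ and all large $j$, the pair $(u_j[I_i],v_j[I_{i+e}])$ is $(\beta,\tau)$-tight. Claim~\ref{clm:scale}(a) shows that $\beta\in\{0,1\}$.

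Since $\phi$ is the integral of its derivative, it remains to show that $\phi'$ is monotone on the set where it exists. If it is not, there are $d_1<d_2<d_3$ with $\phi'(d_1)=\phi'(d_3)\ne\phi'(d_2)$. Take $\tau=\tau_0$, and take one $\rho$ that is small enough for all three points and gives integers $e_1<e_2<e_3$. Write $a_i\eqdef\ell(u_j[I_i])$ and $b_i\eqdef\ell(v_j[I_i])$. If $\phi'(d_2)=0$, then Claim~\ref{clm:scale}(b) gives
\[
 \max(b_{i+e_1},b_{i+e_3})<a_i<b_{i+e_2}
\]
for all $i$ in any prescribed finite range, once $j$ is large. With $p\eqdef e_2-e_1$ and $q\eqdef e_3-e_2$, we get $b_{i-p}<b_i$ and $b_{i+q}<b_i$ for $0\le i\le pq$. Thus
\[
 b_0<b_p<b_{2p}<\dots<b_{pq}\qquad\text{and}\qquad b_0>b_q>b_{2q}>\dots>b_{pq},
\]
which is absurd. If $\phi'(d_2)=1$, both chains are reversed, with the same result.
\end{proof}

A crease is the shape one would expect from two words whose scales increase steadily from left to right. To exclude it, we descend to a length at which the words cease to look balanced.

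\begin{clm}\label{clm:affine}
Every profile is affine, with slope $0$ or $1$.
\end{clm}
\begin{proof}
Suppose that a profile $\phi$, witnessed by $u_j,v_j,F_j$, has two pieces. The functions $-F_j(-x,-y)$ are potentials for the reversed words, so $-\phi(-d)$ is a profile too. We may therefore assume that the left piece has slope $1$. After translating $v_j$ and adding a constant to $F_j$, we have $F_j(x,y)\to\min(x,y)$.

Choose integers $q=q_j\to\infty$ so slowly that, with $m\eqdef q^2$ and for large $j$, both discrepancies are at most $m^{-4}$ and $|F_j(x,y)-\min(x,y)|\le m^{-4}$ on $[0,2]^2$. Let $(x_0,y_0)$ maximize
\[
 F_j(x,y)-\bigl(\tfrac12+m^{-2}\bigr)(x+y)
\]
on $[0,2]^2$. Comparison with the origin shows that $x_0+y_0\le2m^{-2}\le1$. Let $u$ and $v$ be the words $u_j[x_0,x_0+1]$ and $v_j[y_0,y_0+1]$, both moved to $[0,1]$. By maximality, their prefix table is at most $(\frac12+m^{-2})(x+y)$ everywhere.

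Put $M(R)\eqdef\max\bigl(V_m(u[0,R]),V_m(v[0,R])\bigr)$. Then $M(1)\le m^{-3}\leq 1/m$, whereas $M(R)=R$ for small $R$. By repeated halving we find $R\le1$ with $M(R)\le R/m$ and $M(R/2)>R/(2m)$. Restrict $u$ and $v$ to $[0,R]$ and stretch them to length $m$. Swapping their names if necessary, we now have
\[
 V_m(u),V_m(v)\le1,\qquad V_m(u[0,m/2])\ge\tfrac12.
\]
For $x\ge m/2$, the prefix table $F$ of the stretched words satisfies
\begin{equation}\label{eq:three}
\begin{gathered}
 F(x,y)\le\tfrac12(x+y)+\tfrac2m,\\
 F(x,y)\ge\min(x+\tfrac12,\,y-3),\qquad F(x,y)\ge\min(y,\,x-1).
\end{gathered}
\end{equation}
The two lower bounds come from Claim~\ref{clm:runs} and from \eqref{eq:trivial}.

Cut $[m/2,m]$ into $q$ intervals of length $q/2$. The discrepancies of $u$ on them add up to at most $V_m(u)\le1$, and likewise for $v$. So on one of the intervals both discrepancies are at most $2/q$. By \eqref{eq:three}, $F(x,x)-x$ is bounded there. Applying Claim~\ref{clm:limit} on these intervals as $j\to\infty$, we obtain a new profile $\psi$, for which \eqref{eq:three} gives
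\[
 \psi(d)\le d/2,\qquad\psi(d)\ge\min(\tfrac12,d-3),\qquad\psi(d)\ge\min(d,-1)
\]
for all real $d$. The first inequality rules out slope $0$ near $-\infty$ and slope $1$ near $+\infty$. Hence, by Claim~\ref{clm:crease}, $\psi(d)=\min(a,d+b)$ for some $a$ and $b$. The other two inequalities give $a\ge\frac12$ and $b\ge0$. But the first inequality at $d=a-b$ says that $a+b\le0$, a contradiction.
\end{proof}

\begin{clm}\label{clm:gap}
There is an absolute constant $0<\theta_0\leq 1$ with the following property. If $u,v$ have length $n$ and satisfy $\omega(u),\omega(v)\le\theta_0n$ and $\Lambda(u,v)\le(1+\theta_0)n$, then there are $L\ge0$ and an interval $I$ with $|I|\ge\theta_0n$ such that
\[
 \bigl|\Phi_L(u[I])-\Phi_L(v[I])\bigr|\ge|I|/100.
\]
\end{clm}
\begin{proof}
Otherwise, for each $j$ take a counterexample $u_j,v_j$ for $\theta_0=j^{-2}$, rescaled to length $j$. Its discrepancies are at most $1/j$. Applying \eqref{eq:trivial} on $[0,x]$ and on $[x,j]$, we see that its prefix table satisfies $-1/j\le F_j(x,x)-x\le2/j$. By Claims~\ref{clm:limit} and~\ref{clm:affine}, along a subsequence $F_j(t_j+x,t_j+y)-t_j$ converges to $x$ or to $y$, up to an additive constant. Let $I\eqdef[t_j,t_j+1]$. For large $j$, the words $u_j[I]$ and $v_j[I]$ form a $(1,\tau_0)$-tight pair in one of the two orders. By Claim~\ref{clm:scale}(b), the pair $u_j,v_j$ is not a counterexample after all.
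\end{proof}

We are ready to prove Theorem~\ref{thm:trim}. Claim~\ref{clm:slots} loses a multiple of the discrepancy, and we shall recover this loss elsewhere in the word. Put $M\eqdef2004$ and $\theta\eqdef\theta_0/(5000M^2)$, and cut $[0,n]$ into $M$ equal blocks. If some block $B$ has $\Lambda(u[B],v[B])>(1+\theta_0)|B|$, then \eqref{eq:trivial}, applied on both sides of $B$, gives $\Lambda(u,v)\ge n+\theta_0n/M-2\theta n$. Replacing $v$ by $v^\circ$ costs at most $4\theta n$, and we are done.

Otherwise, Claim~\ref{clm:gap} provides an interval in every block. By symmetry, we may assume that at least $1002$ of these intervals $I$ satisfy
\[
 \Phi_L(v[I])\ge\Phi_L(u[I])+|I|/100,
\]
each for its own $L$. Among them fix the one for which $\omega_0\eqdef\omega(u[I])$ is smallest. Its length $\rho$ is at least $\theta_0n/M$, that is, $\rho/1000\ge5M\theta n$. Let $v'$ be $v[I]$ with length $\rho/1000$ removed from each end. Then
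\[
 |v'|_1\ge|u[I]|_1-\frac{\rho}{1000}-\theta n,\qquad\Phi_L(v')\ge\Phi_L(u[I])+\frac{8\rho}{1000}.
\]
Hence $T(v')\ge T(u[I])+\rho/500$, and Claim~\ref{clm:slots} yields $\Lambda(u[I],v')\ge\rho-1001\omega_0$.

Write $u=u_-\,u[I]\,u_+$ and $v^\circ=v_-\,v'\,v_+$. Then $|v_\pm|\ge|u_\pm|+4M\theta n$, while $V_M\le M\theta n$ for all subwords of $u$ and $v$. So Claim~\ref{clm:runs} gives $\Lambda(u_\pm,v_\pm)\ge|u_\pm|+V_M(u_\pm)$. At least $1001$ other intervals lie to the left or to the right of $I$, and $u$ has discrepancy at least $\omega_0$ on each of them. Thus $V_M(u_-)+V_M(u_+)\ge1001\omega_0$, and
\[
 \Lambda(u,v^\circ)\ge n-1001\omega_0+V_M(u_-)+V_M(u_+)\ge n.
\]
Theorem~\ref{thm:trim} follows, and with it Theorems~\ref{thm:main}--\ref{thm:binary}.\qed

\section{Two problems}\label{sec:problems}
Let $\epsilon^*$ be the supremum of those $\epsilon$ for which $O(\log n)$ binary words always include two with a common subsequence of length $(1+\epsilon)\frac n2$. Theorem~\ref{thm:log} shows that $\epsilon^*>0$, and the codes of \cite{BGH} show that $\epsilon^*\le3-2\sqrt2$. What is $\epsilon^*$? We do not know whether it exceeds the value $0.01$ from \cite{BM}, nor whether the number of words needed becomes exponential as soon as $\epsilon>\epsilon^*$.

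The second problem concerns the alphabet. For fixed $r$ and $k$ and large $n$, the coefficient of $(n/k)^{1-1/r}$ in $\LCS(r+k+2,[k]^n)$ lies between $c$ and $Ck^{1/r}$. These bounds have the same order when $r\ge\log_2k$. Is $k^{1/r}$ the correct order for smaller $r$?

\end{document}
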